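# Rigidity of outer billiards that are integrable up to rotation number 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bialy proved that an outer billiard table is an ellipse if its whole exterior is foliated by invariant curves. We show that a bounded annulus suffices. For an arbitrary $C^2$ table of positive curvature, it is enough to have the leaves with rotation numbers in $(0,1/3]$, the last leaf being periodic. For a centrally symmetric table, either of the ranges $(0,1/4]$ and $[1/4,1/3]$, with periodic end leaves, is enough. The symmetric results answer questions of Bialy and Mironov. All three cases come with an area estimate in terms of the Blaschke–Santaló deficit.

## 1. Results

Let $K\subset\mathbb R^2$ be a convex body whose boundary $\gamma$ is $C^2$ with positive curvature, and let $\Omega=\mathbb R^2\setminus K$. The outer billiard map $T:\Omega\to\Omega$ is defined by requiring that the segment from $X$ to $TX$ touch $\gamma$ at its midpoint, in the counterclockwise direction.

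An *invariant circle* is a $T$-invariant continuous simple closed curve in $\Omega$ surrounding $K$. Its rotation number lies in $(0,1/2)$. For $n=3,4$, we call it *$n$-periodic* if all its points have period $n$. Its rotation number is then $1/n$. A region is *foliated* if it is a disjoint union of invariant circles.

### Previous results

Bialy [B] proved that if all of $\Omega$ is foliated, or if all orbits are locally minimizing, then $\gamma$ is an ellipse. To my knowledge this is the best previous result under a foliation hypothesis. For polynomial first integrals, rigidity is due to Tabachnikov [T] and Glutsyuk–Shustin [GS].

More is known for other billiards. For centrally symmetric tables, a foliation up to a 4-periodic circle forces an ellipse for Birkhoff billiards (Bialy–Mironov [BM1]) and for symplectic billiards (Baracco–Bernardi–Nardi [BBN]). Recent preprints of OpenAI [O] treat arbitrarily thin foliated collars for $C^\infty$ Birkhoff billiards. These theorems do not cover outer billiards.

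Bialy and Mironov [BM2, §3] ask whether a centrally symmetric outer billiard must be an ellipse if it is foliated inside, or outside, a 4-periodic circle. In [BM2, §6] they ask the corresponding question for Mather's $\beta$-function.

### New results

**Theorem 1.** *Let $\alpha$ be an invariant circle that is 3-periodic or has rotation number greater than $1/3$. If the annulus between $\gamma$ and $\alpha$ is foliated, then $\gamma$ is an ellipse.*

No symmetry or closeness to an ellipse is assumed. If all of $\Omega$ is foliated, the rotation numbers of the leaves tend to $1/2$ at infinity. Thus Theorem 1 contains Bialy's foliation theorem.

**Theorem 2.** *Let $K$ be centrally symmetric with a 4-periodic invariant circle $\alpha_4$. Then $\gamma$ is an ellipse if any one of the following regions is foliated:*

- *(a) the annulus between $\gamma$ and $\alpha_4$;*
- *(b) the exterior of $\alpha_4$;*
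- *(c) the annulus between $\alpha_4$ and an invariant circle that is 3-periodic or has rotation number greater than $1/3$.*

Parts (a) and (b) answer the question in [BM2, §3]. Part (c) goes further, since its annulus stays away from both the table and infinity. For the unit disc, the annuli needed in Theorems 1 and 2(c) are $1<r<2$ and $\sqrt2<r<2$.

Both theorems follow from a quantitative statement. **Throughout, the origin is the centroid of $K$.** Write $|\cdot|$ for the area of a set, $K^\circ$ for the polar body, $h_K$ for the support function and $\kappa$ for the curvature. Put
$$\delta=\pi^2-|K||K^\circ|,\qquad N=\max_\gamma\Big(h_K^{-2}+\sqrt{\kappa/h_K^{3}}\Big).$$
Let $\mathcal M\subset\Omega$ be the union of the orbits with nonnegative second variation, defined in §2. This set is closed and contains all invariant circles and all locally minimizing orbits.

**Theorem 3.** *Let $\alpha_n$ denote an $n$-periodic invariant circle. Let $A$ be the open annulus*

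- *(i) between $\gamma$ and $\alpha_3$; or*
- *(ii) between $\gamma$ and $\alpha_4$, with $K$ centrally symmetric; or*
- *(iii) between $\alpha_4$ and $\alpha_3$, with $K$ centrally symmetric.*

*Then $|A\setminus\mathcal M|\ge \delta/(7N)$. In particular, $\gamma$ is an ellipse if invariant circles are dense in $A$, or if all orbits in $A$ are locally minimizing.*

**Corollary 4.** *If Mather's $\beta$-function of the outer billiard is differentiable at every point of $(0,1/3]$, then $\gamma$ is an ellipse. For centrally symmetric $K$, differentiability at every point of $(0,1/4]$, or at every point of $[1/4,1/3]$, suffices.*

The case of an arbitrarily thin foliated annulus is not settled here.

We use Bialy's generating function and his weight in E. Hopf's method [B]. The idea of stopping at a periodic circle comes from [BM1]. The link between 3-periodic circles, inscribed triangles and Blaschke's inequality appears in [BBS]. The new steps are the evaluation of the truncated Hopf integral for periods three and four, and its sharp estimate for period three.

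### Classical facts used

- **Birkhoff's theorem.** An essential invariant circle of an area-preserving $C^1$ twist map is a Lipschitz graph. For outer billiards see [B, Theorem 4.1].
- **The Blaschke–Santaló inequality** [Sch, Chapter 10]. With the centroid at the origin, $\delta\ge0$, and $\delta=0$ only for ellipses.
- **Blaschke's triangle inequality** (see [Sa]). Every planar convex body $K$ contains a triangle of area at least $\frac{3\sqrt3}{4\pi}|K|$.
- **Mather's theorem** ([M]; see [BM2, §6]), used only for Corollary 4. The function $\beta$ is convex. If it is differentiable at a rational $\rho$, there is an invariant circle of rotation number $\rho$ consisting of periodic points.

## 2. The generating function and invariant circles

Identify $\mathbb R^2$ with $\mathbb C$, and write $[\cdot,\cdot]$ for the determinant. Parametrize $\gamma$ by $x\in\mathbb R/2|K|\mathbb Z$ so that $[\gamma,\gamma']=1$. Then
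$$\gamma''=-p\gamma,\qquad p=\kappa/h_K^3>0,\qquad |\gamma'|=1/h_K .$$
The curve $\gamma'$ bounds a rotated copy of $K^\circ$, and $[\gamma',\gamma'']=p$. Hence
$$\oint dx=2|K|,\qquad \oint p\,dx=2|K^\circ|. \tag{1}$$
Set $\Lambda=\oint\sqrt p\,dx$. By Cauchy–Schwarz, $\Lambda\le2\sqrt{\pi^2-\delta}$, so
$$\frac\pi2(\Lambda-2\pi)\le-\frac\delta2. \tag{2}$$

For $t>0$ put
$$X_\pm=\gamma(x)\pm t\gamma'(x)=r_\pm e^{\mathrm i\phi_\pm}.$$
Then $TX_-=X_+$. Both maps $X_\pm$ are $C^1$ diffeomorphisms onto $\Omega$ and pull area back to $pt\,dx\,dt$. We use $(x,t)$ as coordinates of the point $X_-$. Differentiation gives
$$u_\pm:=r_\pm^2\,d\phi_\pm=[X_\pm,dX_\pm]=(1+pt^2)\,dx\pm dt, \tag{3}$$
$$dX_\pm=\gamma'\,u_\pm\mp ptX_\pm\,dx. \tag{4}$$

By (3), the lifted map $(x,t)\mapsto(\phi_-,\phi_+)$ is a local diffeomorphism into the strip $0<\phi_+-\phi_-<\pi$. It is proper, since $\phi_+-\phi_-$ tends uniformly to $0$ as $t\to0$ and to $\pi$ as $t\to\infty$. It is therefore a diffeomorphism onto the strip.

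Define $S(\phi_-,\phi_+)=t$, the area of the triangle $0X_-X_+$. Since $dt=(u_+-u_-)/2$, we have
$$S_1=-r_-^2/2,\qquad S_2=r_+^2/2.$$
Thus $S$ is a $C^2$ generating function of $T$. It is the one introduced in [B]. By (3) and (4), its Hessian $dS_1\,d\phi_-+dS_2\,d\phi_+$ is
$$Q(u_-,u_+)=\frac{\langle X_+,\gamma'\rangle}{r_+^2}u_+^2-\frac{\langle X_-,\gamma'\rangle}{r_-^2}u_-^2-\frac{pt}{2(1+pt^2)}(u_-+u_+)^2. \tag{5}$$
In particular $S_{12}<0$. So $T$ is a twist map: for fixed $\phi_-$, the angle $\phi_+$ increases strictly with $r_-$.

Write $Q_X$ for the form (5) at $X_-=X$. Define $\mathcal M$ as the set of $X\in\Omega$ such that
$$\sum_n Q_{T^nX}(\xi_n,\xi_{n+1})\ge0$$
for every finitely supported real sequence $(\xi_n)$. This sum is the second variation of the action $\sum S(\phi_n,\phi_{n+1})$ in the direction $(\xi_n/r_n^2)$. The set $\mathcal M$ is invariant and closed in $\Omega$, and it contains all locally minimizing orbits.

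By Birkhoff's theorem, an invariant circle is a Lipschitz radial graph. On it $\phi_+=f(\phi_-)$, where $f$ is increasing and bi-Lipschitz, and $f(\phi+2\pi)=f(\phi)+2\pi$. Since $2(1+pt^2)\,dx=u_-+u_+$, the coordinate $x$ is an increasing bi-Lipschitz function of $\phi_-$ along the circle. Hence the circle is also a Lipschitz graph $t=t(x)$.

The next two lemmas are standard. We include their proofs.

**Lemma 5 (calibration).** *Let $H(a,b)$ be $C^1$ on $0<b-a<\pi$, with $H(a+2\pi,b+2\pi)=H(a,b)$ and with continuous mixed derivative $H_{12}<0$. Let $f$ be an increasing bi-Lipschitz lift of a circle map. Suppose its graph lies in this strip and*
$$H_2(f^{-1}(a),a)+H_1(a,f(a))=0.$$
*Let $U'(a)=-H_1(a,f(a))$. Then, for some constant $C$,*
$$H(a,b)\ge U(b)-U(a)+C,$$
*with equality when $b=f(a)$. Also, $U(a+2\pi)-U(a)$ is constant.*

*Proof.* Both partial derivatives of $E=H(a,b)+U(a)-U(b)$ vanish on the graph of $f$, so $E$ is constant there. Moreover $\partial_bE=H_2(a,b)-H_2(f^{-1}(b),b)$ has the sign of $b-f(a)$. Finally, $U'$ is periodic. ∎

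Taking $H=S$, we see that orbits on an invariant circle minimize the action with fixed endpoints. So every invariant circle lies in $\mathcal M$.

**Lemma 6** (cf. [O]). *If a foliated annulus has leaves with rotation numbers on both sides of $1/3$, then one of its leaves is 3-periodic.*

*Proof.* The leaves are ordered radial graphs filling an interval on each ray. By Dini's theorem they form a continuous one-parameter family. By the twist property, their maps $f$ increase strictly with the leaf. The leaves of rotation number $1/3$ therefore form a nonempty compact interval.

Suppose this interval is not a point. Almost every point of the region it fills is recurrent, by Poincaré's theorem. A recurrent point of a circle homeomorphism with rotation number $1/3$ satisfies $f^3(\phi)=\phi+2\pi$. By continuity this holds throughout the region, contradicting strict monotonicity.

So there is exactly one such leaf. We have $f^3<\mathrm{id}+2\pi$ on the leaves inside it and $f^3>\mathrm{id}+2\pi$ on those outside it. Equality on the leaf follows by continuity. ∎

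## 3. The truncated Hopf integral

Put $q(X)=Q_X(1,1)$. By (5),
$$q=\partial_t\log\frac{r_+r_-}{1+pt^2}.$$
Since $r_\pm^2|\gamma'|^2=1+\langle X_\pm,\gamma'\rangle^2$, the first two coefficients in (5) are at most $|\gamma'|^2/2$ in absolute value. The third is at most $\sqrt p/4$ in absolute value. Thus $|q|$, $|Q(1,0)|$ and $|Q(0,1)|$ are at most $N$.

**Lemma 7.** *If $A\subset\Omega$ is an invariant set of finite area, then $\int_Aq\ge-N|A\setminus\mathcal M|$.*

*Proof.* Take $\xi_n=1$ for $0\le n\le k$ and $\xi_n=0$ otherwise. For $X\in\mathcal M$ this gives
$$\sum_{n=0}^{k-1}q(T^nX)\ge-2N.$$
Integrate over the invariant set $A\cap\mathcal M$, divide by $k$, and let $k\to\infty$. We obtain $\int_{A\cap\mathcal M}q\ge0$. On the rest of $A$, use $q\ge-N$. ∎

For an invariant circle $\alpha=\{t=t(x)\}$, let $I(\alpha)$ be the area integral of $q$ over the annulus between $\gamma$ and $\alpha$. The ratio $\zeta=X_+/X_-$ lies in the upper half-plane $\mathbb H$, where we use the principal logarithm.

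**Lemma 8.** *With all quantities evaluated at $t=t(x)$,*
$$I(\alpha)=\oint2\sqrt p\,\arctan(t\sqrt p)\,dx+\operatorname{Re}Z,\qquad Z=\oint\log\zeta\;d\log\frac{X_-}{t}. \tag{6}$$

*Proof.* We have $t\,\partial_t\log r_\pm=1-\operatorname{Re}(\gamma/X_\pm)$. Hence
$$ptq=\frac{2p}{1+pt^2}+\operatorname{Re}\Big(\frac{\gamma''}{X_+}+\frac{\gamma''}{X_-}\Big)=\partial_t\Big[2\sqrt p\arctan(t\sqrt p)+\operatorname{Re}\Big(\frac{\gamma''}{\gamma'}\log\zeta\Big)\Big].$$
The bracket vanishes at $t=0$. Integration gives (6) with $\oint\log\zeta\,d\log\gamma'$ in place of $Z$.

Now $\gamma'=X_-(\zeta-1)/(2t)$. The form $\log\zeta\,d\log(\zeta-1)$ is holomorphic on $\mathbb H$, so its integral over a closed curve is zero. ∎

Both $I(\alpha)$ and $\Lambda$ are unchanged by dilations of the plane.

## 4. Period four

**Proposition 9.** *If $K=-K$ and $\alpha_4$ is a 4-periodic invariant circle, then*
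$$I(\alpha_4)=\frac\pi2(\Lambda-2\pi).$$

*Proof.* First, a 4-periodic circle is unique. Suppose two such circles have maps $f$ and $g$, and a point of the first, with angle $\phi$, lies outside the second. Then its whole orbit lies outside the second. The twist property and monotonicity of $g$ give $f^4(\phi)>g^4(\phi)$, although both equal $\phi+2\pi$.

Thus $\alpha_4=-\alpha_4$, and $f$ commutes with translation by $\pi$. The map $f^2-\pi$ is an increasing involution of $\mathbb R$, hence the identity. So $T^2X=-X$ on $\alpha_4$.

Let $\Phi$ express $T|_{\alpha_4}$ in the coordinate $x$. Then $X_-\circ\Phi=X_+$ and $X_+\circ\Phi=-X_-$. Equivalently,
$$\gamma\circ\Phi=t\gamma',\qquad (t\gamma')\circ\Phi=-\gamma .$$
This is the known Radon property of $\gamma$; see [BM2, §3]. Differentiating the first identity and using the second gives, almost everywhere,
$$-\frac{\Phi'}{t\circ\Phi}\,\gamma=t'\gamma'-tp\gamma.$$
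Therefore $t$ is constant and $\Phi'=y^2$, where $y=t\sqrt p$.

Since $\Phi^2(x)=x+|K|$, we get $y\circ\Phi=1/y$. It follows that $\Phi$ preserves $\sqrt p\,dx$. Using $\arctan y+\arctan(1/y)=\pi/2$, we conclude that the first integral in (6) equals $\frac\pi2\Lambda$.

Since $t$ is constant and $\oint\log\zeta\,d\log\zeta=0$,
$$Z=\oint\log\zeta\,d\log X_-=\oint\log\zeta\,d\log X_+ .$$
Substitute $\Phi$ in the first of these integrals. As $\zeta\circ\Phi=-1/\zeta$,
$$Z=\oint(\pi\mathrm i-\log\zeta)\,d\log X_+=-2\pi^2-Z.$$
Hence $Z=-\pi^2$. ∎

## 5. Period three

No symmetry is assumed in this section.

**Proposition 10.** *If $\alpha_3$ is a 3-periodic invariant circle, then*
$$I(\alpha_3)\le\frac\pi2(\Lambda-2\pi)-\frac\delta7.$$

### 5.1. The moving triangle

Indices are taken modulo 3. Let $X_1$ go once around $\alpha_3$, parametrized by its polar angle, and put $X_{j+1}=TX_j$. A dot denotes the derivative in this parameter. Integrals of functions of the triangle are taken over one period. All functions being differentiated are Lipschitz, and identities involving derivatives hold almost everywhere.

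Let $(x_j,t_j)$ be the coordinates of the side from $X_{j+1}$ to $X_{j+2}$. Its midpoint is $\gamma_j=\gamma(x_j)$, and its half-side vector is
$$e_j=t_j\gamma'(x_j)=\gamma_{j+1}-\gamma_{j-1}.$$
Put $\lambda_j=\dot x_j/t_j>0$. Then
$$\dot\gamma_j=\lambda_je_j,\qquad \dot e_j=\lambda_{j+1}e_{j+1}-\lambda_{j-1}e_{j-1}.$$

Since $\sum e_j=0$, the three determinants $[e_j,e_{j+1}]$ coincide. The last formula shows that their common value is constant. After a dilation we may assume
$$[e_j,e_{j+1}]=1.$$
The midpoint triangle then has area $1/2$, and $\sum t_j=2$ is the area of $X_1X_2X_3$.

We have $t_j=[\gamma_j,e_j]$ and $[\gamma_j,e_{j\pm1}]=t_{j\pm1}-1$. Consequently
$$\dot t_j=\lambda_{j-1}(1-t_{j-1})-\lambda_{j+1}(1-t_{j+1}), \tag{7}$$
$$t_j^2\,p(x_j)\,\dot x_j=[e_j,\dot e_j]=\lambda_{j-1}+\lambda_{j+1}. \tag{8}$$

Introduce
$$\tau_j=\frac32t_j,\qquad m_j=\frac{\lambda_{j-1}+\lambda_{j+1}}2,\qquad z_j=\sqrt{\frac{m_j}{\lambda_j\tau_j}}. \tag{9}$$
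Then $\sum\tau_j=3$ and $t_j\sqrt{p(x_j)}=\sqrt3\,z_j$. For an ellipse, $\tau_j=z_j=1$. Each $\gamma_j$ goes once around $\gamma$, so (1) and (8) give
$$\oint\sum_j\lambda_j\tau_j=9|K|,\qquad \oint\sum_j\frac{m_j}{\tau_j^2}=\frac43|K^\circ|. \tag{10}$$

### 5.2. An exact formula

Define
$$G(z)=2\sqrt3\,z\Big(\arctan(\sqrt3\,z)-\frac\pi4\Big),$$
$$B_j=\frac{3-2\tau_j}{4}\left(\frac1{\tau_{j+1}}\log\frac{\tau_j}{\tau_{j-1}}+\frac1{\tau_{j-1}}\log\frac{\tau_j}{\tau_{j+1}}\right).$$

**Lemma 11.**
$$3I(\alpha_3)-\frac{3\pi}2(\Lambda-2\pi)=\oint\sum_j\lambda_j\big(G(z_j)+B_j\big)-\pi^2 .$$

*Proof.* Write (6) once for each of the three sides and add. The first integrals contribute
$$\frac{3\pi}2\Lambda+\oint\sum_j\lambda_jG(z_j).$$
It remains to show that $3Z=-4\pi^2+\oint\sum\lambda_jB_j$.

Since $2t_j=[X_{j+1},X_{j+2}]$, the complex numbers $Y_j=t_jX_j$ have sum zero. Put
$$L_j=\log t_j,\qquad \eta_j=\log(Y_{j+2}/Y_{j+1}).$$
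Each ratio here lies in $\mathbb H$, and $\sum\eta_j=2\pi\mathrm i$. By (6),
$$3Z=\oint\sum_j(\eta_j+L_{j+1}-L_{j+2})\,\big(d\log Y_{j+1}-dL_j-dL_{j+1}\big).$$
We expand this into three groups of terms.

*Terms without $L$.* These are
$$\sum_j\eta_j\,d\log Y_{j+1}=2\pi\mathrm i\,d\log Y_1+\sum_j\eta_j\,d\log(Y_{j+1}/Y_1).$$
Because $\sum Y_j=0$, the last sum is a holomorphic form in the single variable $Y_2/Y_1\in\mathbb H$. Its integral vanishes. This group contributes $(2\pi\mathrm i)^2=-4\pi^2$.

*Terms linear in $L$.* After reindexing, these are
$$\sum_jL_{j+2}\,d\eta_j-\sum_j\eta_j(dL_j+dL_{j+1}).$$
After integration by parts, their integral is $-2\pi\mathrm i\oint d(L_1+L_2+L_3)=0$.

*Terms quadratic in $L$.* Since $\sum_j(L_{j+1}-L_{j+2})=0$, these equal $\sum_j(L_{j+1}-L_{j+2})\,dL_{j+2}$. Their integral is
$$\oint\sum_jL_{j-1}\,dL_j=\frac12\oint\sum_j(L_{j-1}-L_{j+1})\frac{\dot t_j}{t_j}.$$
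Insert (7). The coefficient of $\lambda_j$ is
$$\frac{1-t_j}{2}\left(\frac{L_j-L_{j-1}}{t_{j+1}}+\frac{L_j-L_{j+1}}{t_{j-1}}\right)=B_j .$$
This proves the formula. ∎

### 5.3. Geometric bounds

**Lemma 12.** *In the normalization above, $\tau_j\ge2/3$ and $1\le|K|\le\dfrac{2\pi}{3\sqrt3}$.*

*Proof.* Fix one triangle, and use the height function $h(P)=[\gamma_1-P,e_1]$. It maps $K$ onto an interval $[0,W]$ and equals $1$ at $\gamma_2$ and $\gamma_3$. Let $\ell(h)$ be the length of the chord of $K$ at height $h$, divided by the length of $e_1$. Then $\ell$ is concave, and
$$|K|=\int_0^W\ell\,dh,\qquad \ell(1)=1,\qquad \ell(h)\le2-h. \tag{11}$$
The last inequality holds because $K$ lies in the triangle $X_1X_2X_3$.

*The bound on $\tau_j$.* Let $\ell_0(h)=1+k(1-h)$ be the affine function agreeing with $\ell$ at $4/9$ and at $1$. By (11), $k\le1$. By concavity, $(h-\frac49)(\ell-\ell_0)\ge0$ on $[0,1]$. Hence
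$$\int_0^W\Big(h-\frac49\Big)\ell\,dh\ge\int_0^1\Big(h-\frac49\Big)\ell_0\,dh=\frac{1-k}{18}\ge0.$$
The centroid is the origin, which has height $t_1$. Therefore $t_1\ge4/9$, that is, $\tau_1\ge2/3$. The same argument applies to the other sides.

*The lower bound on $|K|$.* The point of $\gamma$ at height $W$ is a vertex of another midpoint triangle of the family. Its opposite side is parallel to $e_1$, say at height $h_0$. This triangle also has area $1/2$, so $\ell(h_0)(W-h_0)=1$.

By (11), $\ell$ has a supporting line of negative slope at $1$. Applying (11) to the second triangle shows that $\ell$ has a supporting line of positive slope at $h_0$. Thus $h_0\le1$. By concavity, $\ell$ lies above the broken line through $(0,0)$, $(h_0,\ell(h_0))$, $(1,1)$ and $(W,0)$. Integrating,
$$|K|\ge\tfrac12\big(\ell(h_0)+W-h_0\big)\ge1.$$

*The upper bound on $|K|$.* By Blaschke's triangle inequality, it suffices to show that the midpoint triangles have the largest area among triangles in $K$.

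Let $\Gamma(a)$ parametrize $\gamma$ by the direction angle of its tangent. Put $H(a,b)=-[\Gamma(a),\Gamma(b)]$, so that $H_{12}<0$ for $0<b-a<\pi$. Let $f$ send the direction of $e_j$ to that of $e_{j+1}$. The tangent at $\gamma_j$ is parallel to $\gamma_{j+1}-\gamma_{j-1}$, which is exactly the equation required in Lemma 5. By that lemma, the midpoint triangles maximize area among inscribed triangles whose three successive tangent-angle gaps lie in $(0,\pi)$.

A triangle of largest area in $K$ belongs to this class. Indeed, the tangent at each of its vertices is parallel to the opposite side, so the gaps are its exterior angles. ∎

### 5.4. A pointwise inequality

Set
$$c_0=\frac{\pi}{2\sqrt3},\qquad c_1=\frac32-c_0 .$$
We use the bounds $0.9<c_0<0.91$ and $0<c_1<0.6$.

In the next two lemmas, $\lambda_j$ and $\tau_j$ are arbitrary positive numbers with $\sum\tau_j=3$, and $m_j,z_j$ are given by (9). Put
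$$w_j=\frac{c_0}2\Big(\frac1{\tau_{j-1}}+\frac1{\tau_{j+1}}\Big)+\frac{c_1}2\Big(\frac1{\tau_j}-1\Big).$$

**Lemma 13.** $\displaystyle\sum_j\lambda_jG(z_j)\le\sum_j\lambda_jw_j$.

*Proof.* We first show that
$$G(z)\le c_0z^2+c_1(z-1)\qquad\text{for }z\ge1/3. \tag{12}$$
Let $\psi(z)=c_0z+c_1(1-1/z)-G(z)/z$. Then
$$\psi'(z)=c_0+\frac{c_1}{z^2}-\frac6{1+3z^2}=\frac{(z^2-1)(3c_0z^2-c_1)}{z^2(1+3z^2)}.$$
So $\psi$ first increases, then decreases until $z=1$, and then increases. Its minimum on $[1/3,\infty)$ is attained at $1/3$ or at $1$. Since $\psi(1)=0$ and $\psi(1/3)=\frac{10}3c_0-3>0$, (12) follows.

*Case 1: all $z_j\ge1/3$.* We have
$$\lambda_jz_j^2=\frac{m_j}{\tau_j},\qquad \lambda_jz_j\le\frac12\Big(\frac{\lambda_j}{\tau_j}+m_j\Big),\qquad \sum m_j=\sum\lambda_j .$$
Multiplying (12) by $\lambda_j$ and summing gives the claim.

*Case 2: some $z_j<1/3$, say $z_1<1/3$.* Keep all the $\tau_j$ and $\lambda_2,\lambda_3$ fixed, and decrease $\lambda_1$ until $z_1=1/3$. At that endpoint, for $j=2,3$,
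$$z_j^2\ge\frac{\lambda_1/2}{2m_1\tau_j}=\frac1{4z_1^2\tau_1\tau_j}\ge1,$$
because $\tau_1\tau_j\le9/4$. So Case 1 applies there. It now suffices to prove
$$\partial_{\lambda_1}\sum_j\lambda_jG(z_j)\le w_1\qquad\text{whenever }z_1\le1/3. \tag{13}$$

With $y=\sqrt3\,z_1<1$, we have
$$\partial_{\lambda_1}\big(\lambda_1G(z_1)\big)=y\Big(\arctan y-\frac\pi4\Big)-\frac{y^2}{1+y^2}\le0 .$$
Also $G''(z)=12/(1+3z^2)^2>0$, so $G'\le G'(\infty)=3c_0$. For $j=2,3$ this gives
$$\partial_{\lambda_1}\big(\lambda_jG(z_j)\big)=\frac{G'(z_j)}4\sqrt{\frac{\lambda_j}{m_j\tau_j}}\le\frac{3c_0}4\sqrt{\frac{2\lambda_j}{\lambda_1\tau_j}} .$$

Put $\sigma=1/\tau_2+1/\tau_3$. Then $\sigma\ge4/(3-\tau_1)\ge16\tau_1/9$. By Cauchy–Schwarz, the left side of (13) is at most
$$\frac{3c_0}2\,z_1\sqrt{\tau_1\sigma}\le\frac38c_0\sigma .$$
Finally, since $c_0>c_1$,
$$w_1-\frac38c_0\sigma\ge\frac{c_1}2\Big(\frac1{3-\tau_1}+\frac1{\tau_1}-1\Big)>0 .$$
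This proves (13). ∎

**Lemma 14.** *If $\tau_j\ge2/3$, then*
$$w_j+B_j\le\Big(c_0-\frac25\Big)\tau_j+\frac15\Big(\frac1{\tau_{j-1}^2}+\frac1{\tau_{j+1}^2}\Big).$$

*Proof.* Write $(a,b,c)=(\tau_j,\tau_{j+1},\tau_{j-1})$, and let $F$ be the left side minus the right side.

*Case 1: $a\ge3/2$.* Then $a>b$ and $a>c$, so $B_j\le0$. The term containing $c_1$ is negative. For every $b>0$,
$$\frac{c_0}{2b}-\frac1{5b^2}\le\frac{5c_0^2}{16},$$
and likewise for $c$. Therefore
$$F\le\frac58c_0^2-\frac32\Big(c_0-\frac25\Big)<0.52-0.75<0.$$

*Case 2: $2/3\le a\le3/2$.* Put
$$s=b+c\le\frac73,\qquad v=\frac1{bc}\ge\frac4{s^2},\qquad k=\frac34(3-2a)(a-1)\le\frac3{32}.$$
The inequality $\log r\le r-1$ gives $B_j\le kv$. Hence
$$F\le\Big(\frac{c_0s}2+k+\frac25\Big)v-\frac{s^2v^2}5+\frac{c_1}2\Big(\frac1a-1\Big)-\Big(c_0-\frac25\Big)a .$$
For $v\ge4/s^2$, the $v$-derivative of the right side is at most $\frac76c_0+\frac3{32}-\frac65<0$. We may therefore replace $v$ by $4/s^2$:
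$$F\le c_0\Big(\frac2s-a\Big)+\frac{c_1}2\Big(\frac1a-1\Big)+\frac{4k}{s^2}-\frac25\Big(\frac4{s^2}-a\Big).$$

Write $a=1+\varepsilon$, so that $s=2-\varepsilon$. Then
$$\frac2s-a=-\frac\varepsilon2+\frac{\varepsilon^2}{2s},\qquad \frac1a-1=-\varepsilon+\frac{\varepsilon^2}a,$$
$$\frac{4k}{s^2}=\frac{3\varepsilon}4-\frac{3\varepsilon^2(4+\varepsilon)}{4s^2},\qquad \frac4{s^2}-a=\frac{\varepsilon^2(3-\varepsilon)}{s^2}.$$
The linear terms cancel because $c_0+c_1=3/2$. This leaves
$$F\le\frac{\varepsilon^2}{s^2}\Big(\frac{c_0s}2+\frac{c_1s^2}{2a}-\frac{21}5-\frac{7\varepsilon}{20}\Big).$$
Since $s\le7/3$, $a\ge2/3$ and $\varepsilon\ge-1/3$, the bracket is less than $1.07+2.45-4.2+0.12<0$. ∎

### 5.5. Proof of Proposition 10

By Lemmas 12–14, almost everywhere along the family of triangles,
$$\sum_j\lambda_j\big(G(z_j)+B_j\big)\le\Big(c_0-\frac25\Big)\sum_j\lambda_j\tau_j+\frac25\sum_j\frac{m_j}{\tau_j^2}.$$
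Integrate, and apply Lemma 11 and (10):
$$3I(\alpha_3)-\frac{3\pi}2(\Lambda-2\pi)\le9\Big(c_0-\frac25\Big)|K|+\frac8{15}|K^\circ|-\pi^2 .$$

Substitute $|K^\circ|=(\pi^2-\delta)/|K|$ and $|K|=\frac{2\pi}{3\sqrt3}\,\nu$. The right side becomes
$$-2\sqrt3\,\pi\,(1-\nu)\Big(c_0-\frac25-\frac2{5\nu}\Big)-\frac{8\delta}{15|K|}.$$
By Lemma 12,
$$\frac45<\frac{3\sqrt3}{2\pi}\le\nu\le1.$$
Thus $c_0-\frac25-\frac2{5\nu}>c_0-0.9>0$, and the first term is nonpositive. Since $|K|<1.21$ and $\delta\ge0$, the second term is at most $-3\delta/7$. Dividing by 3 completes the proof. ∎

## 6. Proofs of the main results

**Proof of Theorem 3.** In cases (i) and (ii), the integral $\int_Aq$ equals $I(\alpha_3)$ and $I(\alpha_4)$, respectively. By Propositions 10 and 9 and by (2), it is at most $-\delta/2$.

In case (iii), the two circles are disjoint because their rotation numbers differ. By the twist property, $\alpha_4$ is the inner one. The same two propositions give
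$$\int_Aq=I(\alpha_3)-I(\alpha_4)\le-\frac\delta7 .$$

In every case, Lemma 7 yields $|A\setminus\mathcal M|\ge\delta/(7N)$.

If invariant circles are dense in $A$, or if all orbits in $A$ are locally minimizing, then $A\subset\mathcal M$. Hence $\delta=0$, and $K$ is an ellipse by the equality case of the Blaschke–Santaló inequality. ∎

**Proof of Theorem 1.** If $\alpha$ is 3-periodic, apply Theorem 3(i). Otherwise, the leaves converge uniformly to $\gamma$ at one end and to $\alpha$ at the other, by Dini's theorem. Their rotation numbers thus tend to $0$ at one end and exceed $1/3$ near the other. Lemma 6 provides a 3-periodic leaf, and Theorem 3(i) applies to it. ∎

**Proof of Theorem 2.** Part (a) follows from Theorem 3(ii).

In part (c), either the outer circle is 3-periodic or Lemma 6 provides a 3-periodic leaf. Theorem 3(iii) then applies.

In part (b), the leaves tend uniformly to infinity, where $\phi_+-\phi_-\to\pi$. Their rotation numbers tend to $1/2$, so (b) follows from (c). ∎

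**Proof of Corollary 4.** Recall that $\beta(\rho)$ is the least mean action of configurations with $\phi_n/n\to2\pi\rho$. By Mather's theorem, for each rational $\rho$ in the given interval there is an invariant circle of periodic points with rotation number $\rho$. These circles are nested. They include the periodic boundary circles of the corresponding annulus $A$ in Theorem 3.

Apply Lemma 5 with $H=S$ to one of these circles. Here $U'=r^2/2$, so $U(a+2\pi)-U(a)$ is the area $V$ enclosed by the circle. Summing the inequality of Lemma 5 along configurations gives $\beta(\rho')\ge V\rho'+C$, with equality at $\rho'=\rho$. Therefore $V=\beta'(\rho)$.

The derivative of a differentiable convex function is continuous. Also $\beta'(0+)=|K|$, since $n\beta(1/n)$ is the least area of a circumscribed $n$-gon and tends to $|K|$. So the areas enclosed by these circles are dense in the interval between the areas enclosed by the two boundary curves of $A$.

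An open disc in $A$ missing all the circles would produce a gap in this set of areas. Hence invariant circles are dense in $A$, and Theorem 3 applies. ∎
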